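\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\AAA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oh}{\mathcal O}
\newcommand{\sL}{\mathcal L}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\lam}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{example}[subsection]{Example}
\newtheorem{rmk}[subsection]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Constructing smooth Fano varieties \\ without anticanonical sections \\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
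We compute the Hilbert series and the canonical class of the quotient of a polynomial ring by a nonlinear infinitesimal group action. Taking sections of the associated projective variety, we construct, in every positive characteristic, smooth Fano varieties of Picard number one with empty anticanonical system. The number of vanishing anti-plurigenera can be arbitrarily large. The smallest example is a fourfold in characteristic~$2$.
\end{abstract}

\section{Introduction}

This article shows that a smooth Fano variety need not have an effective anticanonical divisor. Over an algebraically closed field of any characteristic $p>0$, we construct two series of smooth Fano varieties $X$ of Picard number one. The first (Theorem~\ref{thm:first}) has
\[
\dim X=3p-2,\qquad H^0(X,-K_X)=0.
\]
The second (Theorem~\ref{thm:second}) exists for every power $q$ of $p$ and in every dimension $n\geq 6q-5$, and has
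\[
H^0(X,-mK_X)=0\quad\text{for }0<m<q.
\]
Thus, even in a fixed characteristic, no single multiple of $-K_X$ is effective on all smooth Fano varieties.

Whether $H^0(X,-K_X)\neq0$ for every smooth Fano variety is a basic case of the effective non-vanishing problem of Ambro and Kawamata~\cite{ambro,kawamata}. Over $\CC$, the answer is positive up to dimension three by Riemann--Roch and Kodaira vanishing. See \cite{kawamata} for dimension four, H\"oring and \'Smiech~\cite{HS} for dimension five, and \cite{PST} for weighted complete intersections. Fano varieties with no anticanonical sections appear in \cite{fletcher,ETW}, but these are singular, and their canonical divisor is not Cartier. In positive characteristic, Kodaira vanishing can fail on smooth Fano varieties \cite{kovacs,totaro}. Smooth Fano threefolds, however, lift to characteristic zero by Kawakami and Tanaka~\cite{KT}, and so have anticanonical sections by semicontinuity. Our example for $p=2$ therefore has the least possible dimension. We know of no earlier smooth example in any characteristic.

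Our result settles the question in positive characteristic only. The examples do not lift to characteristic zero (Remark~\ref{rmk:lift}), and the conjecture over $\CC$ remains open.

We obtain the examples as sections of an ambient variety with known Hilbert series, in the manner of Corti and Reid~\cite{CR}. The ambient variety $W$ is an inseparable quotient of $\PP^N$, and we cut it so as to miss the fixed points, as in the construction of Godeaux and Serre~\cite{serre}. For a linear action, the fixed locus is large and many equations are needed to miss it. We use instead the action generated by the quadratic vector field $\sum x_i^2\,\partial/\partial x_i$. It has no invariants of small positive degree, and only finitely many bad points in $\PP^N$. One equation, of degree independent of $N$, is then enough to miss them.

Quotients by vector fields go back to Rudakov and Shafarevich~\cite{RS}, and Hirokado~\cite{hirokado} used one to construct a non-liftable Calabi--Yau threefold. Inseparable covers twisted by a line bundle, of the kind that occurs below, were studied by Ekedahl~\cite{ekedahl}. The general orbits of our vector field give the rational normal curves through $N+2$ points, studied by Kapranov~\cite{kapranov}.

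Section~\ref{sec:notation} collects notation and standard facts. In Section~\ref{sec:W} we compute the Hilbert series, the local structure and the canonical class of $W$, and show that suitable sections of $W$ are smooth. The two series of Fano varieties are constructed in Section~\ref{sec:fano}. Section~\ref{sec:two} gives equations for the fourfold, and for a related Calabi--Yau threefold.

\section{Definitions and conventions}\label{sec:notation}

\subsection{Algebraic geometry}\label{sec:ag}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $q=p^h$ with $h\geq1$. A smooth Fano variety is a smooth connected projective variety $X$ with $-K_X$ ample. The Hilbert series of a graded vector space $B$ is $P_B(t)=\sum_m(\dim B_m)t^m$.

Let $\sL$ be a line bundle on a smooth variety $Z$. A finite dimensional space of sections of $\sL$ \emph{generates $1$-jets} if it surjects onto $\sL/\gm_z^2\sL$ for every closed point $z\in Z$. In this case, being singular at $z$ imposes $\dim Z+1$ independent linear conditions on a section. A dimension count then shows that the zero scheme of a general section is smooth, in any characteristic. The property of generating $1$-jets is preserved by restriction to a smooth subvariety.

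Let $Y\subset\PP^N$ be a complete intersection of dimension $n\geq3$, possibly singular, defined by an ideal $I\subset S=k[x_0,\dots,x_N]$. Then $Y$ is connected, $H^0(Y,\Oh(m))=(S/I)_m$, and $H^i(Y,\Oh(m))=0$ for $0<i<n$. By the Grothendieck--Lefschetz theorem \cite[XII, Corollaire 3.7]{sga2}, $\Pic Y$ is freely generated by $\Oh_Y(1)$.

\subsection{Representation theory}\label{sec:rep}
Let $\al_q=\Spec k[\tau]/(\tau^q)$ be the $h$-th Frobenius kernel of the additive group. A graded representation of $\al_q$ is a graded vector space $B$ with a linear map
\[
\si=\si_\tau\colon B\to B\otimes k[\tau]/(\tau^q),\qquad \si_0={\rm id},\quad \si_\tau\si_{\tau'}=\si_{\tau+\tau'},
\]
which preserves degrees when $\deg\tau=-1$. An element $b$ is invariant if $\si(b)=b$.

The regular representation is $V=k[u]/(u^q)$, with $\deg u=-1$ and $\si(u)=u-\tau$. For any graded representation $B$, setting $u=0$ gives an isomorphism of graded vector spaces
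\begin{equation}\label{eq:tensor}
(V\otimes B)^{\al_q}\cong B.
\end{equation}
Indeed, $F(u)\in V\otimes B$ is invariant if and only if $\si_\tau F(u-\tau)=F(u)$, where $\si_\tau$ acts on the coefficients. Substituting $\tau=u$ shows that an invariant $F$ equals $\si_u(F(0))$. Conversely, every $\si_u(b)$ is invariant.

\section{Infinitesimal quotients of projective space}\label{sec:W}

\subsection{Hilbert series formula}
Fix $N\geq2$, and let $S=k[x_0,\dots,x_N]$ with the standard grading. Let $\al_q$ act on the algebra $S$ by
\begin{equation}\label{eq:action}
\si(x_i)=\frac{x_i}{1-\tau x_i}=x_i+\tau x_i^2+\dots+\tau^{q-1}x_i^q .
\end{equation}
Since $\tau$ is nilpotent, $\si$ extends to every localisation of $S$. In the variables $u_i=1/x_i$ it is the translation $\si(u_i)=u_i-\tau$, which shows that \eqref{eq:action} is an action. Put
\[
R=S^{\al_q},\qquad W=\Proj R .
\]
All $q$-th powers are invariant. Hence $R$ is finitely generated, and the natural morphism $\pi\colon\PP^N\to W$ is a finite homeomorphism. Taking invariants commutes with inverting a $q$-th power, so $\Oh_W$ is the sheaf of invariant sections of $\pi_*\Oh_{\PP^N}$.

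\begin{theorem}\label{thm:hs}
The Hilbert series of $R$ is
\begin{equation}\label{eq:hs}
P_R(t)=1+\frac{t^{q-1}}{1+t+\dots+t^{q-1}}\left(\frac1{(1-t)^{N+1}}-1\right).
\end{equation}
In particular, $R_m=0$ for $0<m<q$, and $R_q$ has basis $x_0^q,\dots,x_N^q$.
\end{theorem}

\begin{proof}
For one variable $x=1/u$, we have
\[
xk[x]=\bigoplus_{a\geq1}x^{aq}\langle1,u,\dots,u^{q-1}\rangle\cong V\otimes x^qk[x^q]
\]
as graded representations. The irrelevant ideal of $S$ decomposes as
\[
S_+=\bigoplus_{i=0}^N x_ik[x_i]\otimes k[x_{i+1},\dots,x_N].
\]
Therefore $S_+\cong V\otimes B$ for some graded representation $B$. By \eqref{eq:tensor},
\[
P_R(t)-1=P_B(t)=\frac{P_{S_+}(t)}{1+t^{-1}+\dots+t^{1-q}},
\]
which is \eqref{eq:hs}. The expansion begins $1+(N+1)t^q+\cdots$, and this gives the last assertion.
\end{proof}

\subsection{Local coordinates}\label{sec:local}
Let $\Sigma\subset\PP^N$ be the finite set of points whose nonzero coordinates are all equal. Its complement is covered by the open sets
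\[
U_{ij}=\{x_ix_j(x_i-x_j)\neq0\},\qquad i\neq j.
\]
Write $W^\circ=W\setminus\pi(\Sigma)$. Fix $i\neq j$, and put
\[
\lam=\frac1{u_i-u_j}=\frac{x_ix_j}{x_j-x_i},\qquad s=\lam u_i,\qquad z_l=\lam(u_l-u_i)\quad(l\neq i,j).
\]
Then $\lam$ generates $\Oh(1)$ on $U_{ij}$, and
\[
\frac{x_i}{\lam}=\frac1s,\qquad \frac{x_j}{\lam}=\frac1{s-1},\qquad \frac{x_l}{\lam}=\frac1{s+z_l}.
\]
Thus $(s,z)$ identifies $U_{ij}$ with the open subset of $\AAA^1\times(\PP^1)^{N-1}$ where $s\neq0,1$ and $z_l\neq-s$ for all $l$. The hyperplane $x_l=0$ becomes $z_l=\infty$. In these coordinates the action is
\begin{equation}\label{eq:localaction}
\si(\lam)=\lam,\qquad \si(z_l)=z_l,\qquad \si(s)=s-\tau\lam .
\end{equation}

To describe the canonical class we also need semi-invariants. Let
\[
\theta=\prod_{l=0}^N(1-\tau x_l).
\]
For integers $d$ and $c$, let $S(d,c)\subset S_d$ and $\sL(d,c)\subset\pi_*\Oh(d)|_{W^\circ}$ be the subspace and the subsheaf defined by the condition
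\begin{equation}\label{eq:semi}
\theta^c\si(f)=f .
\end{equation}
They depend only on $c$ modulo $q$, because $\theta^q=1$. For example, $S(d,0)=R_d$, and $x_0\cdots x_N\in S(N+1,1)$. We write $L=\sL(1,0)$.

\begin{prop}\label{prop:local}
The variety $W^\circ$ is smooth, and $\pi$ is flat of degree $q$ over it. The sheaves $\sL(d,c)$ are invertible, with
\[
\pi^*\sL(d,c)=\Oh(d),\qquad \sL(d,c)\otimes\sL(d',c')=\sL(d+d',c+c').
\]
Moreover, the canonical bundle is $\omega_{W^\circ}\cong\sL(q-N-2,-2)$.
\end{prop}

\begin{proof}
Let $U'$ be the image of $U_{ij}$ under the map $(s,z)\mapsto(s^q,z)$. It is an open subset of $\AAA^1\times(\PP^1)^{N-1}$. A local function on $U_{ij}$ has a unique expression
\begin{equation}\label{eq:expand}
g=\sum_{a=0}^{q-1}g_as^a,\qquad g_a\in\Oh_{U'},
\end{equation}
and $\si(g)=\sum g_a(s-\tau\lam)^a$ by \eqref{eq:localaction}. If $a$ is the largest index with $g_a\neq0$, then $\si(g)$ has degree $a$ in $\tau$, with leading coefficient $(-\lam)^ag_a$. So the invariant functions are those in $\Oh_{U'}$, and $\pi(U_{ij})\cong U'$. This proves the first assertion.

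Given a point $w\in U_{ij}$, put
\[
\varphi=\frac{x_0\cdots x_N}{\lam^{N+1}}\prod_{l\,:\,x_l(w)=0}z_l .
\]
This function is a unit near $w$, since $z_lx_l/\lam=z_l/(s+z_l)$ takes the value $1$ at $z_l=\infty$. It satisfies $\theta\si(\varphi)=\varphi$. Hence $\lam^d\varphi^c$ is a local generator of $\Oh(d)$ satisfying \eqref{eq:semi}, and
\[
\sL(d,c)=\lam^d\varphi^c\,\Oh_W
\]
near $\pi(w)$. This proves the second assertion. It also shows that the section $x_0\cdots x_N$ of $\sL(N+1,1)$ has a reduced zero divisor $E$, given on $U'$ by $\sum_l\{z_l=\infty\}$.

Finally, consider the rational section
\[
\eta_{ij}=\lam^{-N-q}\,d(s^q)\wedge\bigwedge_{l\neq i,j}dz_l
\]
of $\omega_{W^\circ}\otimes L^{-N-q}$. Its divisor on $U'$ is $-2E$. We claim that, up to sign, $\eta_{ij}$ is independent of the pair $(i,j)$. We may check this using the differentials of the field $F=k(W)(\lam)$ of invariant rational functions in $x_0,\dots,x_N$, which is purely transcendental over $k(W)$.

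Since $\lam\in F$, we have $\lam^{-q}d(s^q)=d(u_i^q)$. This does not depend on $i$, because $u_i^q-u_l^q$ is the $q$-th power of $u_i-u_l\in F$. Next, put $v_1=u_i-u_j$, and let $v_2,\dots,v_N$ be the differences $u_l-u_i$ for $l\neq i,j$. Then
\[
\lam^{-N}\bigwedge_l dz_l=v_1^N\bigwedge_{a=2}^Nd\Big(\frac{v_a}{v_1}\Big)
=\sum_{a=1}^N(-1)^{a-1}v_a\,dv_1\wedge\dots\wedge\widehat{dv_a}\wedge\dots\wedge dv_N .
\]
Changing $(i,j)$ transforms the $v_a$ by an integer matrix of determinant $\pm1$, and multiplies this form by that determinant. This proves the claim. It follows that
\[
\omega_{W^\circ}\cong L^{N+q}(-2E)\cong\sL(q-N-2,-2).\qedhere
\]
\end{proof}

\subsection{Constructing smooth sections}
To obtain Fano varieties, we have to cut $W$ by equations of degree less than $N$. The next result gives smooth sections in degrees that do not depend on $N$.

\begin{prop}\label{prop:jets}
The space $S(d,c)$ generates $1$-jets of $\sL(d,c)$ on $W^\circ$ in each of the following cases:
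\begin{enumerate}
\item[(a)] $d\geq3q-2$, and $c$ is arbitrary;
\item[(b)] $(d,c)=(2q,0)$.
\end{enumerate}
\end{prop}

\begin{proof}
For a local section $f$ of $\Oh(d-q+1)$, let $T(f)$ be the coefficient of $\tau^{q-1}$ in $\theta^c\si(f)$. Near a point $w\in U_{ij}$, write $f=\lam^{d-q+1}\varphi^cg$, with $g$ as in \eqref{eq:expand}. Then
\[
T(f)=(-1)^{q-1}\lam^d\varphi^cg_{q-1}.
\]
So on $W^\circ$ we have an $\Oh_W$-linear surjection
\[
T\colon\pi_*\Oh(d-q+1)\to\sL(d,c).
\]
It sends polynomials to polynomials, and hence $S_{d-q+1}$ into $S(d,c)$.

Let $\gn$ be the maximal ideal of $w$ in $\PP^N$, and $\gm$ that of $\pi(w)$ in $W$. Put $s_0=s-s(w)$. Let $y_l=z_l-z_l(w)$ if $z_l(w)$ is finite, and $y_l=1/z_l$ otherwise. Then
\[
\gn=(s_0,y),\qquad \gm=(s_0^q,y).
\]
Recall that $S_e$ surjects onto $\Oh(e)/\gn^{r}\Oh(e)$ whenever $e\geq r-1$.

In case (a), we have $\gn^{2q}\subset\gm^2\Oh_{\PP^N}$ and $d-q+1\geq2q-1$. So $S_{d-q+1}$ surjects onto $\Oh(d-q+1)/\gm^2\Oh(d-q+1)$. Applying $T$ gives the result.

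In case (b), let $J=(s_0^q)+\gm^2\subset\Oh_W$. Then $\gn^{q+1}\subset J\Oh_{\PP^N}$ and $d-q+1=q+1$. The same argument shows that $R_{2q}$ surjects onto $L^{2q}/JL^{2q}$. It remains to reach the line $JL^{2q}/\gm^2L^{2q}$. Since $s=x_j/(x_j-x_i)$, we can write $s_0=\ell/\ell'$, where $\ell$ and $\ell'$ are linear forms and $\ell'(w)\neq0$. The invariant $(\ell\ell')^q=s_0^q\cdot(\ell')^{2q}$ spans this line.
\end{proof}

We now take general elements $f_1\in R_{2q}$ and $f_2\in S(d,2)$, where $d\geq3q-2$, and consider the subschemes
\[
X_{2q}=\{f_1=0\}\qquad\text{and}\qquad X_{2q,d}=\{f_1=f_2=0\}
\]
of $W^\circ$. We keep the notation $L$ and $\sL(m,c)$ for the restrictions of these bundles.

\begin{prop}\label{prop:sections}
Let $X$ be $X_{2q}$ or $X_{2q,d}$, and suppose that its expected dimension, $n=N-1$ or $n=N-2$ respectively, is at least $3$.
\begin{enumerate}
\item[(1)] $X$ is a smooth connected projective variety of dimension $n$. The bundle $L$ is ample, and generates $\Pic X$ modulo torsion.
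\item[(2)] For $X_{2q}$ we have $\omega_X\cong\sL(3q-N-2,-2)$ and $L^n=2$. For $X_{2q,d}$ we have $\omega_X\cong L^{3q+d-N-2}$ and $L^n=2d$.
\item[(3)] $H^0(X,\sL(m,c))=S(m,c)$ for $0\leq m\leq q$ and all $c$.
\end{enumerate}
\end{prop}

\begin{proof}
The space $R_{2q}$ contains all the $x_i^{2q}$, so $f_1$ vanishes at no point of the finite set $\Sigma$. Hence $X$ is closed in $W$, and is projective. By Proposition~\ref{prop:jets} and Section~\ref{sec:ag}, it is smooth of dimension $n$.

The scheme $Y=\pi^{-1}(X)$ is the complete intersection in $\PP^N$ with ideal $I=(f_1)$ or $I=(f_1,f_2)$. The map $\pi\colon Y\to X$ is a finite flat homeomorphism of degree $q$, and $\pi^*L=\Oh_Y(1)$. So $X$ is connected, $L$ is ample, and $L^n=(\deg Y)/q$. The $q$-th power of every local function on $Y$ lies in $\Oh_X$, so the kernel of $\pi^*\colon\Pic X\to\Pic Y$ is killed by $q$. As $\Pic Y$ is freely generated by $\pi^*L$, we obtain (1). The canonical bundles in (2) follow from Proposition~\ref{prop:local} by adjunction.

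For (3), note that $d\geq2q$, so $I$ contains no nonzero form of degree less than $2q$. By faithful flatness, pullback gives an injection
\[
H^0(X,\sL(m,c))\subset H^0(Y,\Oh(m))=(S/I)_m=S_m ,
\]
whose image contains $S(m,c)$. Let $f\in S_m$ be in the image. Locally along $Y$, it is congruent modulo $I$ to a section satisfying \eqref{eq:semi}. The ideal $I$ is stable under $\si$, since its generators are semi-invariants. So the coefficient of each power of $\tau$ in $\theta^c\si(f)-f$ vanishes on the scheme $Y$, and lies in $I$. These coefficients are forms of degree at most $m+q-1<2q$. They are therefore zero, and $f\in S(m,c)$.
\end{proof}

\section{Fano varieties without anticanonical sections}\label{sec:fano}

\subsection{The hypersurface}
We first take $q=p$ and use a single equation.

\begin{theorem}\label{thm:first}
Over $k$, there is a smooth Fano variety $X$ of dimension $n=3p-2$ and Picard number one with
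\[
(-K_X)^n=2\qquad\text{and}\qquad H^0(X,-K_X)=0 .
\]
Moreover, smooth Fano varieties with empty anticanonical system exist in every dimension $n\geq3p-2$.
\end{theorem}

\begin{proof}
Let $q=p$, $N=3p-1$ and $X=X_{2p}$. By Proposition~\ref{prop:sections}, $X$ is smooth of dimension $3p-2$ and Picard number one, and $\omega_X^{-1}\cong\sL(1,2)$. This bundle differs from $L$ by torsion, so it is ample of degree $2$.

By Proposition~\ref{prop:sections}(3), an anticanonical section is a linear form $f=\sum a_ix_i$ with $\theta^2\si(f)=f$. The coefficient of $\tau$ in this equation gives
\[
\sum_ia_ix_i^2=2\Big(\sum_ix_i\Big)\Big(\sum_ia_ix_i\Big).
\]
Comparing the coefficients of $x_i^2$, we get $a_i=2a_i$. Hence $f=0$.

For the last assertion, apply the K\"unneth formula to $X\times\PP^r$.
\end{proof}

\subsection{The codimension two section}
The second equation was chosen to cancel the torsion in the canonical class of $W^\circ$. The first anti-plurigenera can then be read off from the Hilbert series~\eqref{eq:hs}.

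\begin{theorem}\label{thm:second}
Let $q=p^h$ with $h\geq 1$, and let $n\geq6q-5$. Over $k$, there is a smooth Fano variety $X$ of dimension $n$ and Picard number one with
\[
h^0(X,-mK_X)=0\quad\text{for }0<m<q,\qquad h^0(X,-qK_X)=n+3 .
\]
Moreover, the system $|-qK_X|$ is base point free.
\end{theorem}

\begin{proof}
Let $N=n+2$ and $d=n-3q+3$, so that $d\geq3q-2$. Take $X=X_{2q,d}$. By Proposition~\ref{prop:sections}, $X$ is smooth of dimension $n$ and Picard number one. Since $3q+d-N-2=-1$, we have $\omega_X^{-1}\cong L$. So $X$ is Fano, and $H^0(X,-mK_X)=R_m$ for $0\leq m\leq q$. By Theorem~\ref{thm:hs}, this space is zero for $0<m<q$. For $m=q$ it has the basis $x_0^q,\dots,x_N^q$, and these sections have no common zero.
\end{proof}

\begin{rmk}\label{rmk:lift}
We can also compute the Hilbert polynomial of $X=X_{2q}$ or $X_{2q,d}$. Filter $\pi_*\Oh(m)$ on $W^\circ$ by the degree of $\si(f)$ in $\tau$. By the calculation following \eqref{eq:expand}, taking the leading coefficient identifies the successive quotients with $L^m,L^{m+1},\dots,L^{m+q-1}$. Restricting to $X$, we get
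\[
\sum_{a=0}^{q-1}\chi(X,L^{m+a})=\chi(Y,\Oh(m)).
\]
This recurrence has only one polynomial solution. Comparison with the Hilbert series of $S/I$ shows that $\chi(X,L^m)$ is the Hilbert polynomial of
\begin{equation}\label{eq:chi}
\frac{t^{q-1}(1+t^q)}{(1-t)^N}\qquad\text{or}\qquad\frac{t^{q-1}(1+t^q)(1-t^d)}{(1-t)^N}
\end{equation}
respectively. For the values of $N$ in Theorems~\ref{thm:first} and~\ref{thm:second}, these rational functions have degree $-q$. So $\chi(X,L^m)$ is the coefficient of $t^m$ for all $m>-q$. In particular,
\[
\chi(X,\Oh_X)=0 .
\]
A smooth Fano variety in characteristic zero has $\chi(\Oh)=1$. Hence none of the varieties in the two theorems lifts to characteristic zero.
\end{rmk}

\section{Quartics in characteristic two}\label{sec:two}

\subsection{The invariant quartics}
Let $p=q=2$. Then $R$ is the kernel of the derivation $D=\sum x_i^2\,\partial/\partial x_i$, and $\omega_{W^\circ}\cong L^{-N}$. By \eqref{eq:hs}, $R_4$ has dimension $\binom{N+2}2+\binom{N+1}3$. It contains the squares of quadrics and the forms $D(x_ix_jx_l)$, so its general element is
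\begin{equation}\label{eq:quartic}
f_1=\sum_{i\leq j}a_{ij}\,x_i^2x_j^2+\sum_{i<j<l}b_{ijl}\,x_ix_jx_l(x_i+x_j+x_l).
\end{equation}
The variety $X=X_4$ is the quotient of the quartic $Y=\{f_1=0\}\subset\PP^N$ by $D$. The filtration of Remark~\ref{rmk:lift} becomes the exact sequence
\begin{equation}\label{eq:seq}
0\to L^m\to\pi_*\Oh_Y(m)\xrightarrow{\ D\ }L^{m+1}\to0 .
\end{equation}
Let $N\geq4$. Taking $m=0$ and using $H^0(X,L)=0$, we get $H^1(X,\Oh_X)=0$. Taking $m=-1$, we get $H^1(X,L^{-1})\cong k$, so Kodaira vanishing fails on $X$.

\subsection{Examples}

\begin{example}
The fourfold of Theorem~\ref{thm:first} has the following data.
\begin{itemize}
\item Input: $N=5$, and a general quartic \eqref{eq:quartic} in six variables.
\item Canonical class: $-K_X=L$, with $(-K_X)^4=2$.
\item Anti-plurigenera: $h^0(X,-K_X)=0$ and $h^0(X,-2K_X)=6$.
\item Hilbert polynomial: $\chi(X,-mK_X)=\binom{m+3}4+\binom{m+1}4$, by \eqref{eq:chi}.
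\end{itemize}
Here $\chi(X,-K_X)=1$, so Riemann--Roch gives a positive number, but it is accounted for entirely by higher cohomology.
\end{example}

\begin{example}
With one variable fewer, we obtain a smooth threefold.
\begin{itemize}
\item Input: $N=4$, and a general quartic \eqref{eq:quartic} in five variables.
\item Canonical class: $K_X=0$.
\item Cohomology: $H^1(X,\Oh_X)=H^2(X,\Oh_X)=0$, by \eqref{eq:seq} and Serre duality.
\item Polarisation: $L^3=2$, $h^0(X,L)=0$ and $h^0(X,L^2)=5$.
\end{itemize}
Thus $X$ is a Calabi--Yau threefold of Picard number one, carrying an ample line bundle with no sections. Over $\CC$ this is impossible, by Riemann--Roch, Kodaira vanishing and Miyaoka's inequality $c_2(X)\cdot L\geq0$.
\end{example}

\end{document}
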